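\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nR}{\mathbb{R}}
\newcommand{\nQ}{\mathbb{Q}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mg}[1]{\mathfrak{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{myprop}[mythm]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[mythm]{Definition}
\newtheorem{myoss}[mythm]{Remark}
\newtheorem{myces}[mythm]{Counterexample}

\title{Rigidification of holomorphic germs in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Favre--Jonsson and Ruggiero proved that a dominant holomorphic germ of $(\nC^2,0)$ becomes rigid at some infinitely near point. We consider dominant germs $f$ of $(\nC^d,0)$ for arbitrary $d$. We prove that if the critical set of $f$ contains no invariant analytic germ of positive dimension, then an iterate of $f$ becomes rigid along a subvariety of the exceptional divisor of a modification. The two-dimensional statement itself is false for every $d\ge3$. For $d\ge4$ our hypothesis cannot be dropped, and the subvariety cannot be taken to be a point, whatever iterate is used. As an application, the asymptotic attraction rate of every dominant germ is an algebraic integer of degree at most $d$.
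\end{abstract}

\section*{Introduction}

The purpose of this paper is to find out how much of the rigidification theorem for germs of $(\nC^2,0)$ survives in higher dimensions. We work with the following objects.

\begin{mydef}
A holomorphic germ $f:(\nC^d,0)\to(\nC^d,0)$ is \textbf{dominant} if $J=\det df$ does not vanish identically. Its \textbf{critical set} is $\mc C(f)=\{J=0\}$. An irreducible analytic germ $Y\neq\{0\}$ at the origin is \textbf{invariant} if it is the smallest analytic germ containing $f(Y)$. We write $c(f)$ for the order of vanishing of $f$ at $0$. The \textbf{asymptotic attraction rate} of $f$ is
\[
c_\infty(f)=\lim_n c(f^n)^{1/n}=\sup_n c(f^n)^{1/n}.
\]
\end{mydef}

Note that $c_\infty(f)>1$ exactly when $df_0$ is nilpotent. By a \textbf{modification} we mean a proper bimeromorphic map $\pi:X\to(\nC^d,0)$ with $X$ smooth.

\begin{mydef}\label{def:rigid}
Let $\pi$ be a modification, $Z\subseteq\pi^{-1}(0)$ an irreducible subvariety, and $\hat f=\pi^{-1}\circ f\circ\pi$. The triple $(\pi,Z,\hat f)$ is a \textbf{rigidification of $f$ along $Z$} if:
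\begin{enumerate}[(i)]
\item $\hat f$ is holomorphic at a general point of $Z$, and maps $Z$ dominantly to itself;
\item at a very general point of $Z$, the germ $\mc C^\infty(\hat f)=\bigcup_n\mc C(\hat f^n)$ is empty or is a divisor with normal crossings;
\item $\hat f$ maps $\mc C^\infty(\hat f)$ into itself near such points.
\end{enumerate}
\end{mydef}

When $Z$ is a point, this says that $\hat f$ is a rigid germ in the sense of Favre \cite{F}, and we speak of a rigidification \textbf{at a point}. For $d=2$ such a rigidification always exists. Favre and Jonsson \cite{FJ} proved this for superattracting germs, and Ruggiero \cite{R12} for all dominant germs.

Later work has enlarged the two-dimensional theory. Gignac and Ruggiero \cite{GR} treated normal surface singularities, and Shibata \cite{Sh} studied attraction rates on arbitrary regular local rings of dimension two. In higher dimensions, contracting rigid germs were partially classified in \cite{R13}, but we know of no general theorem that produces them. The proofs in dimension two use the tree structure of the space of valuations, which is lost when $d\ge3$.

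Our main result holds in every dimension.

\begin{mythm}\label{thm:main}
Let $f:(\nC^d,0)\to(\nC^d,0)$ be a dominant germ such that $\mc C(f)$ contains no invariant germ. Then an iterate $f^N$ admits a rigidification $(\pi,Z,\hat f)$, with $\pi$ an isomorphism outside the origin.

If $df_0$ is nilpotent, we can also require the following near a general point of $Z$. The critical set of $\hat f$ is the exceptional divisor $D_1\cup\dots\cup D_q$, and $\hat f^*D_i=\sum_j a_{ij}D_j$, where $(a_{ij})$ is a matrix of positive integers with spectral radius $c_\infty(f)^N$.
\end{mythm}

In contrast with the case $d=2$, there is a hypothesis, and $Z$ may have positive dimension. Both features are unavoidable.

\begin{mythm}\label{thm:counter}
\begin{enumerate}[(i)]
\item For every $d\ge3$ there is a homogeneous polynomial germ that satisfies the hypothesis of Theorem \ref{thm:main} and has no rigidification at a point. For $d\ge4$ it can be chosen so that none of its iterates has one.
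\item For every $d\ge4$ there is a dominant polynomial germ with $df_0=0$, none of whose iterates has a rigidification along any subvariety.
\end{enumerate}
\end{mythm}

So the main theorem of \cite{R12} holds in dimension $d$ only if $d\le2$. Nevertheless its classical consequence \cite[Theorem A]{FJ} holds in all dimensions, with no hypothesis on the critical set.

\begin{mythm}\label{thm:rate}
Let $f:(\nC^d,0)\to(\nC^d,0)$ be any dominant germ. Then $c_\infty=c_\infty(f)$ is an algebraic integer of degree at most $d$, whose conjugates have modulus at most $c_\infty$. Moreover there is $\delta>0$ such that $\delta c_\infty^n\le c(f^n)\le c_\infty^n$ for all $n$.
\end{mythm}

The integrality of $c_\infty$ was asked, for local endomorphisms of finite length, in \cite[Question 6]{MMS} (see also \cite{Sh}). Theorem \ref{thm:rate} settles the case of holomorphic germs at a smooth point.

We follow the plan of \cite{FJ}: find an eigenvaluation, find a basin of attraction, and read off a rigid germ. Eigenvaluations in higher dimensions have been constructed in other settings. Dang--Favre \cite{DF} and Abboud--Xie \cite{AX} obtain them at infinity of affine varieties when $\lambda_1^2>\lambda_2$, and deduce from the value group that $\lambda_1$ is algebraic. Yoshikawa \cite{Y} obtains divisorial ones for int-amplified endomorphisms. We use instead a fixed point theorem on dual complexes.

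The main difficulty is the basin of attraction of an eigenvaluation that is not quasimonomial. We prove stability with the approximation method of Ein--Lazarsfeld--Smith \cite{ELS}. We then prove attraction with a Lyapunov function built from Temkin's K\"ahler seminorms \cite{T}.

The paper has four sections. Section 1 collects the tools on valuations and constructs eigenvaluations. Sections 2, 3 and 4 prove Theorems \ref{thm:main}, \ref{thm:rate} and \ref{thm:counter} respectively. We close with the questions that remain open.

\section{The Valuative Space}

\subsection*{Valuations}

Let $R=\nC\{z_1,\dots,z_d\}$, with maximal ideal $\mg m$, order function $\ord$ and fraction field $K$. Let $L=\nC(z_1,\dots,z_d)$ and $\partial_i=\partial/\partial z_i$. For a dominant germ $f$, we write $\varphi(g)=g\circ f$. This is an injective endomorphism of $R$.

A \textbf{semivaluation} is a map $u:R\to[0,\infty]$ with
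\[
u(gh)=u(g)+u(h),\qquad u(g+h)\ge\min(u(g),u(h)),
\]
$u(1)=0$, $u(0)=\infty$ and $0<u(\mg m)<\infty$. Here $u(\mg a)=\min_{g\in\mg a}u(g)$ for an ideal $\mg a$. It is a \textbf{valuation} if it is finite on $R\setminus\{0\}$, and then it extends to $K$. We set $f_*u=u\circ\varphi$.

We order and topologize semivaluations pointwise on $R$. The space $\mc V=\{u : u(\mg m)=1\}$ is compact. Since $u(g)$ is the limit of the values of $u$ on the Taylor polynomials of $g$, equalities and weak inequalities between semivaluations can be tested on polynomials. By Abhyankar's inequality, the finite values of $u$ span a $\nQ$-vector space of dimension at most $d$, and the residue field of $u$ has finite transcendence degree over $\nC$.

\subsection*{Modifications}

A \textbf{model} is a smooth projective birational modification $\pi:X\to\nC^d$ that is an isomorphism outside $0$, such that $\mg m\mc O_X$ is invertible and $\pi^{-1}(0)$ has simple normal crossings. Models form a directed set, and every $\mg m$-primary ideal is invertible on some model.

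The \textbf{chart} of a valuation $u$ on $X$ is the local ring $S\subset K$ of $X\times_{\nC^d}\operatorname{Spec}R$ at the center of $u$. It is a regular local ring, and a localization of a finitely generated $R$-algebra. Its \textbf{exceptional parameters} $x_1,\dots,x_r$ are local equations of the components of $\pi^{-1}(0)$ through the center. A \textbf{monomial} of $S$ is a unit of $S$ times a Laurent monomial in the $x_i$.

Every element of $S$ is a quotient $a/b$ with $a,b\in R$ and $b$ a monomial of $S$. Indeed, if $a$ and $b$ are coprime in $R$, then a prime of $S$ dividing $b$ also divides $a$, and so it is exceptional.

Let $r_Xu$ be the monomial valuation in the $x_i$ with weights $u(x_i)$, and let $\Delta_X=r_X(\mc V)$. We use the following standard facts.
\begin{enumerate}[(F1)]
\item One has $r_Xu\le u$. Equality holds on the monomials of $S$, and hence on the $\mg m$-primary ideals that are invertible on $X$. The map $r_X:\mc V\to\Delta_X$ is continuous, and $\Delta_X$ is homeomorphic to the dual complex of $\pi^{-1}(0)$. See \cite{BFJ,JM}.
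\item The homotopy type of $\Delta_X$ does not depend on $X$ \cite{Th}. So $\Delta_X$ is contractible, as it is a point for the blow-up of the origin.
\item Given finitely many rational hyperplanes in the cone $\nR_{\ge0}^r$ of weights of the $x_i$, there is a toroidal modification of $X$ that is a model and whose fan refines the subdivision by these hyperplanes. See \cite{KKMS}.
\end{enumerate}

Let $\nu$ be a valuation with value group $\Gamma$. A chart $S$ of $\nu$ is \textbf{adapted} if the values $\nu(x_i)$ form a basis of $\Gamma\otimes\nQ$, and the residue field of $\nu$ is algebraic over that of $S$.

\begin{mylem}\label{lem:adapted}
Let $G\subset K^*$ be finite. Every model is dominated by one on which the chart $S$ of $\nu$ is adapted, every $g\in G$ is a monomial of $S$, and $g\in S$ whenever $\nu(g)\ge0$.
\end{mylem}

\begin{proof}
Enlarge $G$ so that $\nu(G)$ spans $\Gamma\otimes\nQ$ and $G$ contains lifts of a transcendence basis of the residue field. For $g=a/b\in G$ with $a,b\in\mg m$, take $l$ with $\nu(\mg m^l)>\nu(a),\nu(b)$. Make the ideals $(a)+\mg m^l$, $(b)+\mg m^l$ and $(a,b)+\mg m^l$ invertible. In the chart, each of them is generated by any of its elements of minimal value. So $a$ and $b$ are monomials, and $b$ divides $a$ if $\nu(g)\ge0$.

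The vector $(\nu(x_i))$ lies in a rational subspace of dimension $\dim(\Gamma\otimes\nQ)$. By (F3) we can make it lie in a cone of that dimension, and the new chart is adapted.
\end{proof}

\subsection*{Differential Forms}

Let $F\supseteq\nC$ be a field with a real valuation $u$ that is trivial on $\nC$. For a $\nC$-derivation $D$ of $F$, put
\[
u(D)=\inf_{g\in F^*}u(Dg/g).
\]

\begin{mylem}\label{lem:der}
Let $F'\supseteq F$ be an extension of real valued fields.
\begin{enumerate}[(i)]
\item If $F'/F$ is algebraic, the extension $D'$ of $D$ to $F'$ satisfies $u(D')=u(D)$.
\item Suppose that $F$ is algebraically closed, $F'=F(y)$, and $\sup_{a\in F}u(y-a)<\infty$. Then for every $\eps>0$ there is an extension $D'$ with $u(D')\ge u(D)-\eps$.
\end{enumerate}
\end{mylem}

\begin{proof}
(i) We may assume that $u(D)$ and $[F':F]$ are finite. Then $D$ is continuous, and we can pass to completions. The residue characteristic is zero, so the extension is now an unramified extension followed by a tower of totally ramified radical extensions.

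Each step has a generator $e$ whose powers form an orthogonal basis, so it suffices to check that $u(De/e)\ge u(D)$. In the unramified step, $u(e)=0$ and $De=-P^D(e)/P'(e)$. Here $P$ is monic with integral coefficients, $u(P'(e))=0$, and $P^D$ is obtained by applying $D$ to the coefficients of $P$. In a radical step $e^n=b$, we have $De/e=Db/(nb)$.

(ii) Choose $a\in F$ with $u(y-a)\ge u(y-b)-\eps$ for all $b\in F$, and set $D'(y-a)=0$. Then
\[
u(D'(y-b))=u(D(a-b))\ge u(D)+u(a-b)\ge u(D)+u(y-b)-\eps .
\]
The group $F'^*$ is generated by $F^*$ and the elements $y-b$, so we are done.
\end{proof}

The next definition is the additive form of Temkin's K\"ahler seminorm \cite{T}.

\begin{mydef}
For a valuation $u$ and a rational $k$-form $\omega\in\Omega^k_L$, let $u(\omega)$ be the supremum of $\min_iu(a_i)$ over all expressions
\[
\omega=\sum_ia_i\,d\log b_{i1}\wedge\dots\wedge d\log b_{ik},\qquad a_i,b_{ij}\in L^*.
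\]
The \textbf{log discrepancy} of $u$ is $A(u)=u(dz)$, where $dz=dz_1\wedge\dots\wedge dz_d$.
\end{mydef}

The map $\omega\mapsto u(\omega)$ is ultrametric, and $u(a\omega)=u(a)+u(\omega)$. The map $u\mapsto u(\omega)$ is lower semicontinuous. For derivations $D_j$ of $L$, or of a valued extension of $L$, we have
\begin{equation}\label{eq:pair}
u(\omega(D_1,\dots,D_k))\ge u(\omega)+\textstyle\sum_ju(D_j).
\end{equation}
Since $(\partial_ig/g)\,dz=\pm\, d\log g\wedge\bigwedge_{j\ne i}dz_j$, we get
\begin{equation}\label{eq:izumi}
u(\partial_ig)\ge u(g)-A(u),\qquad u(g)\le A(u)\ord(g).
\end{equation}
The second inequality follows from the first by differentiating $\ord(g)$ times, and it extends from polynomials to $R$. If $A(u)<\infty$, then \eqref{eq:pair} and \eqref{eq:izumi} show that $u(\omega)<\infty$ for all $\omega\ne0$.

Conversely, suppose that a semivaluation satisfies $u(\partial_ig)+C\ge u(g)$ for all $i$ and all polynomials $g$. Then $u\le C\ord$, so $u$ is a valuation, and $A(u)\le dC$ by \eqref{eq:pair}.

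In a chart $S$ of $u$ on a model $X$, complete the exceptional parameters by units to get algebraic local coordinates $b_1,\dots,b_d$. Then
\[
dz=a\,d\log b_1\wedge\dots\wedge d\log b_d,
\]
where $a$ is a monomial of $S$. The derivations $b_j\partial/\partial b_j$ preserve $S$ and the ideals $(x_i)$, so they do not decrease monomial valuations on $K$. Hence
\begin{equation}\label{eq:Amon}
A(r_Xu)=u(a)\le A(u).
\end{equation}

The next statement is a case of the invariance of K\"ahler seminorms under tame extensions \cite{T}. We include a proof.

\begin{myprop}\label{prop:jac}
Let $h$ be a dominant polynomial germ and $u$ a valuation with $A(u)<\infty$. Then $u(h^*\omega)=(h_*u)(\omega)$ for all $\omega\in\Omega_L^k$. In particular $A(h_*u)=A(u)+u(\det dh)$.
\end{myprop}

\begin{proof}
Put $u'=h_*u$. The inequality $u(h^*\omega)\ge u'(\omega)$ is clear, and it gives $A(u')<\infty$.

Since $\Omega^d_L$ is a line, for $\eps>0$ we can write $dz=a\,d\log b_1\wedge\dots\wedge d\log b_d$ with $u'(a)\ge A(u')-\eps$. Let $D_j=b_j\partial/\partial b_j$. Replacing $b_j$ by $g$ in this wedge product gives $a^{-1}(D_jg/g)\,dz$, a form on which $u'\ge0$. Therefore $u'(D_j)\ge-\eps$.

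View $D_j$ as a derivation of $h^*L$. By Lemma \ref{lem:der}(i) it extends to the finite extension $L$, with $u(D_j)\ge-\eps$. Write $\omega=\sum_Ia_I\,d\log b_I$, and apply \eqref{eq:pair} to $h^*\omega$. We get
\[
u'(\omega)\ge\min_Iu'(a_I)\ge u(h^*\omega)-k\eps.\qedhere
\]
\end{proof}

On the valuative tree, thinness is strictly increasing. The following is our substitute for this fact. Put $\alpha_k=dz_1\wedge\dots\wedge dz_k$.

\begin{myprop}\label{prop:strict}
Let $w\le u$ be distinct valuations of finite log discrepancy. Then $w(\alpha_k)<u(\alpha_k)$ for some $k$.
\end{myprop}

\begin{proof}
Let $L_i=\nC(z_1,\dots,z_i)$, and let $\rho_i(u)=-u(\partial_i|_{L_i})\le A(u)$. We first show that
\begin{equation}\label{eq:radii}
u(\alpha_k)=\rho_1(u)+\dots+\rho_k(u).
\end{equation}
For $P_i\in L_i$ with $\partial_iP_i\ne0$, we have
\[
\alpha_k=\prod_i(P_i/\partial_iP_i)\;d\log P_1\wedge\dots\wedge d\log P_k .
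\]
This proves ``$\ge$''.

For the converse, extend $u$ to $\bar L$. By Lemma \ref{lem:der}(i), $u(\partial_i|_{\bar L_i})=-\rho_i(u)$. In particular $u(z_i-a)\le\rho_i(u)$ for $a\in\bar L_{i-1}$. Using the two parts of the lemma alternately, extend $\partial_i|_{\bar L_i}$ to a derivation $D_i$ of $\bar L$ with $u(D_i)\ge-\rho_i(u)-\eps$. Then $\alpha_k(D_1,\dots,D_k)=1$, and \eqref{eq:pair} proves ``$\le$''.

Now let $k$ be minimal such that $w\ne u$ on $L_k$, and put $F=L_{k-1}$. Then $w\le u$ on $F[z_k]$. Let $P\in F[z_k]$ have minimal degree among the polynomials with $w(P)<u(P)$. Then $w(\partial_kP)=u(\partial_kP)$.

We claim that $w(\sum a_iP^i)=\min_iw(a_iP^i)$ for all $a_i\in F$. If not, keep only the terms of minimal value and divide by a power of $P$. We obtain $Q=a_0+\sum_{i>0}a_iP^i$, in which all non-zero terms have $w$-value $w(a_0)$, and $w(Q)>w(a_0)$. The terms with $i>0$ have $u$-value larger than $u(a_0)$. So $u(Q)=w(a_0)<w(Q)$, a contradiction.

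By the claim, the derivation $P\,\partial/\partial P$ of $F(P)$ has $w\ge0$. By Lemma \ref{lem:der}(i), so does its extension $(P/\partial_kP)\,\partial_k$ to $L_k$. Thus
\[
\rho_k(w)\le w(P)-w(\partial_kP)<u(P)-u(\partial_kP)\le\rho_k(u).
\]
Since $\rho_i(w)=\rho_i(u)$ for $i<k$, we conclude by \eqref{eq:radii}.
\end{proof}

The argument for the next lemma comes from \cite{ELS}.

\begin{mylem}\label{lem:ELS}
Let $\nu$ be a valuation with $A=A(\nu)<\infty$, and let $\eps>0$. There is a finite set $G\subset R\setminus\{0\}$ such that every valuation $u$ with $u\ge\nu$ on $G$ satisfies $u\ge(1-\eps)\nu$.
\end{mylem}

\begin{proof}
Take $\lambda>0$ with $\lambda/(\lambda+A+1)\ge1-\eps$, and let $G$ generate the ideal $\mg a=\{g:\nu(g)\ge\lambda\}$. Let $g\in\mg m$ be a non-zero polynomial. Choose a rational number $t=k/m$ with $\lambda+A\le t\nu(g)\le\lambda+A+1$.

Consider a log resolution of $g$. At the center of $\nu$, write $dz=a\,d\log b_1\wedge\dots\wedge d\log b_d$ in local coordinates adapted to the normal crossing divisor. If $h$ lies in the multiplier ideal $\mc J(g^t)$, then $(ha)^m/g^k$ is regular there. So $\nu(h)\ge t\nu(g)-\nu(a)\ge\lambda$, and $\mc J(g^t)\subseteq\mg a$.

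The subadditivity theorem \cite{DEL} gives $g^k\in\mc J(g^{mt})\subseteq\mc J(g^t)^m\subseteq\mg a^m$. Hence $u(g)\ge\lambda/t\ge(1-\eps)\nu(g)$.
\end{proof}

\subsection*{Eigenvaluations}

\begin{mythm}\label{thm:eigen}
Let $f$ be a dominant germ. Then $c=c_\infty(f)$ is finite, and there is $\nu\in\mc V$ with $f_*\nu=c\nu$. We can choose $\nu$ so that, if $c>1$ and $\nu(J)<\infty$, then $\nu$ is a valuation with $A(\nu)<\infty$.
\end{mythm}

\begin{proof}
Let $X$ be a model. The map $\mu\mapsto r_X(f_*\mu)/\mu(\varphi\mg m)$ is a continuous self-map of $\Delta_X$. By (F2) and the Lefschetz theorem it has a fixed point $\mu=\mu_X$. Thus
\[
r_X(f_*\mu)=c_X\mu,\qquad c_X=\mu(\varphi\mg m)\ge1.
\]
By (F1), $f_*\mu\ge c_X\mu$. Iterating and using \eqref{eq:izumi}, we get $c_X^n\le A(\mu)\,c(f^n)$. So $c_X\le c$.

Write $dz=a\bigwedge d\log b_j$ in the chart of $\mu$, and $dz=a'\bigwedge d\log b'_j$ in the chart of $f_*\mu$, as in \eqref{eq:Amon}. Pulling back the second expression by $f$ gives
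\[
Ja=\varphi(a')\det\big(D_j(\varphi b_i')/\varphi b_i'\big),\qquad D_j=b_j\partial/\partial b_j .
\]
The determinant has $\mu\ge0$. So $\mu(J)+A(\mu)\ge A(r_Xf_*\mu)$, that is,
\begin{equation}\label{eq:bound}
(c_X-1)A(\mu_X)\le\mu_X(J).
\end{equation}
With \eqref{eq:izumi}, this gives $c_X\le1+\ord J$.

Along a subnet of the models, $\mu_X\to\nu\in\mc V$ and $c_X\to c'$, with $c'$ finite and $c'\le c$. Fix $g\in\mg m$ and $l\ge1$. As soon as $(g)+\mg m^l$ is invertible on $X$, (F1) gives
\[
\min(\mu_X(\varphi g),\,lc_X)=c_X\min(\mu_X(g),\,l).
\]
Passing to the limit and then letting $l\to\infty$, we find $f_*\nu=c'\nu$. Since $\nu\ge\ord$, we have $c(f^n)\le\nu(\varphi^n\mg m)=c'^n$. So $c'=c$.

If $c>1$ and $\nu(J)<\infty$, then \eqref{eq:bound} shows that eventually $A(\mu_X)\le C$ for some constant $C$. The inequalities $\mu_X(\partial_ig)+C\ge\mu_X(g)$ pass to the limit. So $\nu$ is a valuation with $A(\nu)<\infty$.
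\end{proof}

\begin{myoss}\label{oss:kernel}
If $f_*\nu=c\nu$, the prime ideal $\mg p=\{\nu=\infty\}$ satisfies $\mg p\ne\mg m$ and $\varphi^{-1}(\mg p)=\mg p$. So it defines an invariant germ. Under the hypothesis of Theorem \ref{thm:main} we therefore have $\nu(J)<\infty$.
\end{myoss}

\section{Rigidification}

\subsection*{Basins of attraction}

In this subsection and the next, $\nu\in\mc V$ is a valuation with
\[
f_*\nu=c\nu,\qquad c=c_\infty(f)>1,\qquad A(\nu)<\infty .
\]
All charts are charts of $\nu$. We put $f_\bullet u=c^{-1}f_*u$.

Let $\Gamma$ be the value group of $\nu$, and let $V=\Hom(\Gamma,\nR)$, with its natural rational structure. Let $\iota\in V$ be the inclusion $\Gamma\subset\nR$. Define a rational automorphism $M$ of $V$ by $(M\beta)(\gamma)=\beta(c\gamma)$. Then $M\iota=c\iota$. The operator $M$ is annihilated by the minimal polynomial of $c$. So it is diagonalizable, and its eigenvalues are the conjugates of $c$.

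Fix an adapted chart $S_0$ in which $J$ is a monomial, with exceptional parameters $x_1,\dots,x_r$. Let $\mc W$ be the set of valuations that vanish on the units of $S_0$. They are non-negative on $S_0$, because a local ring is additively generated by its units. For $u\in\mc W$, define $\beta(u)\in V$ by $\beta(u)(\nu(x_i))=u(x_i)$.

Let $S\supseteq S_0$ be an adapted chart on a higher model. The $x_i$ generate a subgroup of finite index in the group of monomials of $S$ modulo units. Hence
\begin{equation}\label{eq:lin}
u(g)=\beta(u)(\nu(g))\quad\text{if $u$ vanishes on $S^*$ and $g$ is a monomial of $S$.}
\end{equation}

\begin{mylem}\label{lem:dom}
For $S$ as above, every $u\in\mc W$ close enough to $\nu$ dominates $S$.
\end{mylem}

\begin{proof}
Write $S=B_{\mg q}$, where $B=S_0[h_1,\dots,h_l]$ and $\mg q=B\cap\{\nu>0\}$. The residues of the $h_j$ are algebraic over the residue field of $S_0$. So $\mg q$ is maximal, and there are monic polynomials $P_j$ over $S_0$ with $P_j(h_j)\in\mg q$.

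If $u$ is close to $\nu$, it is positive on the $P_j(h_j)$ and on a finite set of generators of $\mg q$. The first condition gives $u(h_j)\ge0$. The second then shows that the center of $u$ on $B$ contains $\mg q$, and so equals $\mg q$.
\end{proof}

For $0<\eps<1$ we set
\begin{align*}
\mc W_\eps&=\{u\in\mc W:(1-\eps)\nu\le u\le(1+\eps)\nu\},\\
\mc N_\eps&=\{u\in\mc W_\eps: u\le\nu,\ \beta(u)=\iota,\ A(u)\le A(\nu)\}.
\end{align*}
The set $\mc N_\eps$ is a compact subset of $\mc V$ containing $\nu$. Every neighborhood of $\nu$ contains $\mc W_\eps$ for small $\eps$. So Lemmas \ref{lem:adapted} and \ref{lem:dom}, together with \eqref{eq:lin}, show that
\begin{equation}\label{eq:const}
\text{for each $g\in K^*$, we have $u(g)=\nu(g)$ on $\mc N_\eps$ when $\eps$ is small.}
\end{equation}

\begin{myprop}\label{prop:basin}
For all small $\eps$ the following hold.
\begin{enumerate}[(i)]
\item $f_\bullet\mc W_\eps\subseteq\mc W_\eps$, and $\beta(f_\bullet u)=c^{-1}M\beta(u)$ for $u\in\mc W_\eps$.
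\item $f_\bullet\mc N_\eps\subseteq\mc N_\eps$, and $f_\bullet^nu\to\nu$ for every $u\in\mc N_\eps$.
\end{enumerate}
\end{myprop}

\begin{proof}
(i) Since $\nu\circ\varphi=c\nu$, Lemma \ref{lem:adapted} gives an adapted chart $S_1\supseteq S_0$ that contains $\varphi(S_0)$, and in which the $\varphi(x_i)$ are monomials. For small $\eps$, every $u\in\mc W_\eps$ dominates $S_1$. So $f_\bullet u\in\mc W$, and the formula follows from \eqref{eq:lin}. The two inequalities defining $\mc W_\eps$ are preserved because $f_\bullet$ is monotone and fixes $\nu$.

(ii) We first replace $f$ by a polynomial map. Fix $l>A(\nu)+\nu(J)+1$, and let $h$ be a polynomial map with $h\equiv f$ modulo $\mg m^l$. Then $\nu(\det dh)=\nu(J)$. For $u\in\mc N_\eps$, Proposition \ref{prop:jac} gives
\[
A(h_*u)\le A(\nu)+\nu(J)<l .
\]
For a polynomial $g$, consider Taylor's formula
\[
g\circ f=\sum_I\frac1{I!}\,(\partial^Ig\circ h)\,(f-h)^I .
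\]
By \eqref{eq:izumi} applied to $h_*u$, each term with $I\ne0$ has $u$-value larger than that of $g\circ h$. So $f_*u=h_*u$, and Proposition \ref{prop:jac} becomes
\begin{equation}\label{eq:forms}
c\,(f_\bullet u)(\omega)=u(h^*\omega)\qquad(u\in\mc N_\eps).
\end{equation}
For $\omega=dz$ and $u=\nu$, this reads $cA(\nu)=A(\nu)+\nu(J)$. It follows that $A(f_\bullet u)\le A(\nu)$ on $\mc N_\eps$. Together with (i), this shows that $\mc N_\eps$ is invariant.

We now construct a Lyapunov function. In each space $\Omega^k_L$ choose a maximal family of non-zero forms $\omega_j$ that is orthogonal, meaning that
\[
\nu\Big(\sum a_j\omega_j\Big)=\min_j\nu(a_j\omega_j)\quad\text{for all }a_j\in L .
\]
Such a family is linearly independent, hence finite. It need not be a basis. Using the families of all degrees $k$ together, set
\[
\eta(u)=\max\Big(0,\ \max_j\big(\nu(\omega_j)-u(\omega_j)\big)\Big).
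\]
By lower semicontinuity, $\eta$ is bounded on $\mc N_\eps$. We claim that for each $\omega\ne0$ and all small $\eps$,
\begin{equation}\label{eq:key}
u(\omega)\ge\nu(\omega)-\eta(u)\qquad(u\in\mc N_\eps).
\end{equation}

By maximality, we can write $\omega=\sum a_j\omega_j+\omega'$ with
\[
\nu(\omega')>\nu(\omega)=\min_j\nu(a_j\omega_j).
\]
Since this inequality is strict, $\omega'$ is a sum of terms $a\,d\log b_1\wedge\dots\wedge d\log b_k$ with $\nu(a)\ge\nu(\omega)$. Apply \eqref{eq:const} to these finitely many coefficients $a$ and to the $a_j$. We get $u(\omega')\ge\nu(\omega)$ and $u(a_j\omega_j)\ge\nu(\omega)-\eta(u)$. This proves \eqref{eq:key}.

Take $\eps$ so small that \eqref{eq:key} holds for all the forms $h^*\omega_j$ and $\alpha_k$. By \eqref{eq:forms},
\[
c\,(f_\bullet u)(\omega_j)=u(h^*\omega_j)\ge\nu(h^*\omega_j)-\eta(u)=c\,\nu(\omega_j)-\eta(u).
\]
Thus $\eta(f_\bullet u)\le\eta(u)/c$ on $\mc N_\eps$.

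Consequently $\eta(w)=0$ for every $w\in\bigcap_nf_\bullet^n(\mc N_\eps)$. For such $w$ we have $w\le\nu$, and $w(\alpha_k)\ge\nu(\alpha_k)$ for all $k$ by \eqref{eq:key}. Proposition \ref{prop:strict} gives $w=\nu$. So the decreasing compact sets $f_\bullet^n(\mc N_\eps)$ shrink to $\nu$.
\end{proof}

\subsection*{Nilpotent case}

Let $S$ be an adapted chart with exceptional parameters $y_1,\dots,y_r$. We identify its cone of weights with
\[
\{\beta\in V:\beta(\nu(y_i))\ge0\text{ for all }i\},
\]
and write $\mu_\beta$ for the monomial valuation with weights $\beta(\nu(y_i))$. The point $\iota$ lies in no rational hyperplane. So in any toroidal subdivision it is interior to a cone $\sigma'$ of dimension $r$. The corresponding chart $S'$ is adapted, and has the same residue field as $S$.

\begin{myprop}\label{prop:mono}
The powers of $M/c$ are bounded. Moreover we can choose $S$, $S'$ as above and an integer $n_0$ such that:
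\begin{enumerate}[(i)]
\item for $n\ge n_0$, $\varphi^n$ maps $S$ into $S'$, and maps monomials of $S$ to monomials of $S'$;
\item $\varphi^n(J)$ is a monomial of $S'$ for every $n\ge0$.
\end{enumerate}
\end{myprop}

\begin{proof}
Fix $\eps$ as in Proposition \ref{prop:basin}. Let $G$ be the set given by Lemma \ref{lem:ELS} for $\eps/3$. Choose an adapted chart $S\supseteq S_0$ in which the elements of $G$ are monomials, and let $\mu=\mu_\iota$. By (F1) and \eqref{eq:Amon}, we have $(1-\eps/3)\nu\le\mu\le\nu$ and $\mu\in\mc N_\eps$. So $f_\bullet^n\mu\to\nu$.

For $0<\delta<\eps/3$, let
\[
\Sigma=\{\beta\in V:|\beta(\nu(y_i))-\nu(y_i)|\le\delta\,\nu(y_i)\text{ for all }i\}.
\]
For $\beta\in\Sigma$ we have $(1-\delta)\mu\le\mu_\beta\le(1+\delta)\mu$, so $\mu_\beta\in\mc W_\eps$. Put $u_n=f_\bullet^n\mu_\beta$. Then for all $n$,
\[
u_n\in\mc W_\eps,\qquad\beta(u_n)=(M/c)^n\beta,\qquad(1-\delta)f_\bullet^n\mu\le u_n\le(1+\delta)f_\bullet^n\mu .
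\]
The map $u\mapsto\beta(u)$ is bounded on $\mc W_\eps$, and $\Sigma$ has non-empty interior. So the powers of $M/c$ are bounded.

By the last inequalities and Lemma \ref{lem:dom}, we can fix $\delta$ and $n_0$ so that $u_n$ dominates $S$ for all $\beta\in\Sigma$ and $n\ge n_0$. If $g$ is a monomial of $S$ and $n\ge n_0$, then \eqref{eq:lin} gives
\begin{equation}\label{eq:dominant}
\mu_\beta(\varphi^ng)=c^nu_n(g)=(M^n\beta)(\nu(g))=\beta(\nu(\varphi^ng)).
\end{equation}
For $g=J$ this holds for all $n\ge0$, since $J$ is a monomial of $S_0$.

By (F3), choose $\sigma'\subseteq\nR_{\ge0}\Sigma$. Let $y'_i$ be the exceptional parameters of $S'$. The valuations $\ord_{y_i'}$ are the $\mu_{\beta_i}$, where the generators $\beta_i$ of $\sigma'$ form the basis dual to the $\nu(y'_i)$.

Suppose that $g\in R$ and that \eqref{eq:dominant} holds, and put $e_i=\ord_{y_i'}(\varphi^ng)$. Then $\nu(\varphi^ng)=\sum e_i\nu(y_i')$. So $\varphi^n(g)/\prod y_i'^{\,e_i}$ is an element of $S'$ with $\nu$-value $0$, that is, a unit. Hence $\varphi^ng$ is a monomial of $S'$. This proves (ii). It also proves the second half of (i), because every monomial of $S$ is a quotient of two monomials lying in $R$.

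Finally let $g=a/b\in S$, with $a,b\in R$ and $b$ a monomial of $S$. For $n\ge n_0$, $\varphi^nb$ is a monomial of $S'$, so $\varphi^ng$ can have poles only along the $y'_i$. But $\ord_{y_i'}(\varphi^ng)\ge0$, since $u_n$ dominates $S$. So $\varphi^ng\in S'$.
\end{proof}

\begin{mythm}\label{thm:nilp}
Suppose that $c=c_\infty(f)>1$, and that $f_*\nu=c\nu$ for a valuation $\nu\in\mc V$ with $A(\nu)<\infty$. Then all the conclusions of Theorem \ref{thm:main} hold for $f$. Moreover $c$ is an algebraic integer whose conjugates have modulus at most $c$.
\end{mythm}

\begin{proof}
We keep the notation of Proposition \ref{prop:mono}.

\emph{Step 1: an invariant cone.} Since the powers of $M/c$ are bounded, the conjugates of $c$ have modulus at most $c$. Let $c_1,\dots,c_m$ be those of modulus $c$. We recall an argument from \cite{B}. The product of the $c_j$ is $\pm c^m$. A Galois automorphism sending $c$ to $c_i$ preserves the modulus of this product, so it permutes the $c_j$. Hence $c_i^m=c^m$.

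It follows that $(M/c)^{mn}$ converges to a projection $\Pi$ onto the $c^m$-eigenspace of $M^m$, with $\Pi\iota=\iota$. Choose a rational $v\in V$ so close to $\iota$ that $\beta_*=\Pi v$ is interior to $\sigma'$. Let $W$ be the span of the vectors $M^{mn}v$, $n\ge0$.

The characteristic polynomial of $M^m|_W$ is the minimal polynomial of $c^m$. So $\Pi W=\nR\beta_*$. The smallest rational subspace containing $\beta_*$ is $M^m$-invariant, and hence equals $W$.

By (F3), we can refine the fan so that $\beta_*$ lies in the relative interior of an arbitrarily narrow cone $\sigma\subset W$. This cone spans $W$. We take it so narrow that $\sigma\setminus\{0\}$ lies in the interior of $\sigma'$ and is mapped by $\Pi$ into $\nR_{>0}\beta_*$. For a large multiple $N\ge n_0$ of $m$ we then have
\begin{equation}\label{eq:cone}
M^N(\sigma\setminus\{0\})\subseteq\operatorname{relint}\sigma .
\end{equation}

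\emph{Step 2: an invariant local ring.} Let $\Lambda=\sum\nZ\,\nu(y_i)$. For $\gamma\in\Lambda$, let $y^\gamma$ be the Laurent monomial in the $y_i$ of value $\gamma$. Let $\kappa$ be the residue field of $S$. Put
\[
C=S[y^\gamma:\gamma\in\Lambda\cap\sigma^\vee],\qquad
\mg q=\mg m_SC+(y^\gamma:\gamma\in\Lambda\cap\sigma^\vee,\ \gamma\notin\sigma^\perp).
\]
Then $C/\mg q=\kappa[\Lambda\cap\sigma^\perp]$. The ring $S_\sigma=C_{\mg q}$ dominates $S'$. It is the local ring of the subdivided model $\pi:X\to\nC^d$ at the generic point of a subvariety $Z\subseteq\pi^{-1}(0)$.

By Proposition \ref{prop:mono}, $\varphi^N$ maps $S$ into $S'$. This homomorphism is local, since $\nu\circ\varphi^N=c^N\nu$. Also
\[
\varphi^N(y^\gamma)=e_\gamma\,y^{c^N\gamma},\qquad e_\gamma\in S'^*.
\]
By \eqref{eq:cone}, $\varphi^N$ maps $C$ into $S_\sigma$, and $\mg q$ into the maximal ideal of $S_\sigma$. The induced map from $\kappa[\Lambda\cap\sigma^\perp]$ to its fraction field preserves $\kappa$, and sends distinct monomials to non-zero multiples of distinct monomials. So it is injective.

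Therefore $\varphi^N$ is a local endomorphism of $S_\sigma$. This means that the lift $\hat f$ of $f^N$ to $X$ satisfies condition (i) of Definition \ref{def:rigid}.

\emph{Step 3: the critical set.} The exceptional components $D_1,\dots,D_q$ through $Z$ correspond to the rays of $\sigma$. Near a general point of $Z$ we have $\hat f^*D_i=\sum a_{ij}D_j$, where $(a_{ij})$ is the matrix of $M^N|_W$ in the primitive generators of $\sigma$. Its entries are positive integers by \eqref{eq:cone}, and its spectral radius is $c^N$. In particular $c$ is an algebraic integer.

The Jacobian $j$ of $\pi$ is a unit times a Laurent monomial in the $y_i$. Up to a unit, the Jacobian of $\hat f$ is
\[
\frac{j}{\varphi^N(j)}\prod_{n<N}\varphi^n(J).
\]
This is a monomial of $S_\sigma$ by Proposition \ref{prop:mono}. So $\mc C(\hat f)\subseteq D=\bigcup D_i$.

Conversely, each $D_j$ is critical. If $q\ge2$, it is mapped into $\bigcap D_i$, which has codimension at least $2$. If $q=1$, it has multiplicity $c^N\ge2$. Thus $\mc C(\hat f)=D=\hat f^{-1}(D)$ near a general point of $Z$, which gives conditions (ii) and (iii).
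\end{proof}

\subsection*{General result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $df_0$ is nilpotent, combine Theorem \ref{thm:eigen}, Remark \ref{oss:kernel} and Theorem \ref{thm:nilp}. If $df_0$ is invertible, $f$ is already rigid.

Otherwise choose coordinates $(x,w)\in\nC^e\times\nC^{d-e}$, with $0<e<d$, such that $df_0=E\oplus E'$ with $E$ invertible and $E'$ nilpotent. The operator $\theta\mapsto\theta\circ E-E'\theta$ is invertible on homogeneous polynomial maps of each degree. So we can solve, degree by degree, for an invariant formal graph $\hat Y=\{w=\theta(x)\}$ with $\theta=O(|x|^2)$.

The map $f$ is a formal automorphism of $\hat Y$. So the ideal of germs vanishing on $\hat Y$ defines an invariant germ. By hypothesis, $J|_{\hat Y}\ne0$.

Let $F=f^d=(F_1,F_2)$, so that $dF_0=E^d\oplus0$. Its Jacobian $J_F$ has finite order $a$ on $\hat Y$. Fix $l>\max(a,1)$, and change coordinates so that $\theta=O(|x|^{l+1})$. Then $F_2(x,0)=O(|x|^{l+1})$.

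Blow up the origin. Then blow up, $l-1$ times, the intersection of the last exceptional divisor with the strict transform of $\{w=0\}$. We obtain coordinates $(\xi,t,y)$ with $x=\xi\cdot(1,t)$ and $w=\xi^ly$. In these coordinates
\[
F_1=\xi\big(E^d(1,t)+O(\xi)\big),\qquad F_2=O(\xi^{l+1}),\qquad J_F=\xi^a\big(J_0(t)+O(\xi)\big),
\]
with $J_0\not\equiv0$.

Let $Z$ be the closure of $\{\xi=y=0\}$. The lift $\hat F$ is holomorphic at a general point of $Z$, and induces a projective automorphism of $Z$. There, $\xi\circ\hat F$ is $\xi$ times a unit, the divisor $\{\xi=0\}$ is contracted to $Z$, and the Jacobian of $\hat F$ is a power of $\xi$ times a unit. So $\mc C^\infty(\hat F)=\{\xi=0\}$, and $F$ is rigidified along $Z$.
\end{proof}

\section{Attraction Rates}

To remove the hypothesis on the critical set, we approximate $f$ by germs in $2d$ variables whose critical set is a well chosen hyperplane.

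\begin{mylem}\label{lem:hyper}
If $df_0$ is nilpotent, there are local coordinates in which $\{z_1=0\}$ contains no invariant germ.
\end{mylem}

\begin{proof}
For a suitable norm, $\|f(p)\|\le\|p\|/2$ on a small ball $U$. If $p\in U$ and $f^d(p)\ne0$, then the points $0,p,f(p),\dots,f^d(p)$ are distinct.

Let $\mc H$ be the space of polynomials of degree at most $d+1$ vanishing at $0$. For such $p$, the conditions $h(f^i(p))=0$, $0\le i\le d$, on $h\in\mc H$ are independent. So the pairs $(p,h)$ satisfying them form a manifold of dimension $\dim\mc H-1$, whose projection to $\mc H$ has measure zero.

Choose $h$ outside this projection, with $dh_0\ne0$. An invariant germ inside $\{h=0\}$ would be mapped to $0$ by $f^d$, which is impossible. Take $z_1=h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $c=c_\infty(f)$, and let $\nu$ be as in Theorem \ref{thm:eigen}. The $\nQ$-span of the finite values of $\nu$ is non-zero, has dimension at most $d$, and is stable under multiplication by $c$. So $c$ is algebraic of degree at most $d$. The case $c=1$ is trivial, so assume $c>1$ and use the coordinates of Lemma \ref{lem:hyper}.

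For $l\ge1$ and $\tau\in\nC$, define a germ of $(\nC^{2d},0)$ by
\[
F_l(z,w)=\big(f(z)+\tau z_1^lw,\ z_1^lz\big).
\]
The Taylor coefficients of $F_l^n$ are polynomials in $\tau$. For $\tau=0$, the first $d$ components of $F_l^n$ are $f^n$. So we can fix a very general $\tau\ne0$ such that
\[
c(F_l^n)\le c(f^n)\quad\text{for all $l$ and $n$}.
\]
Equality holds when $l>c(f^n)$. Therefore $c_\infty(F_l)\le c$, and $c_\infty(F_l)\to c$ as $l\to\infty$.

The differential of $F_l$ at $0$ is nilpotent, and its Jacobian is $\pm(l+1)\tau^dz_1^{2dl}$. An $F_l$-invariant germ in $\{z_1=0\}$ would lie in $\{w=0\}$, and would then be $f$-invariant. So there is none. By Theorem \ref{thm:eigen} and Remark \ref{oss:kernel}, $F_l$ has an eigenvaluation $\nu_l$ with $A(\nu_l)<\infty$.

By Theorem \ref{thm:nilp}, $c_\infty(F_l)$ is an algebraic integer whose conjugates have modulus at most $c_\infty(F_l)\le c$. Its degree is at most $2d$. There are only finitely many such numbers, so $c=c_\infty(F_l)$ for some $l$. This proves the first assertion.

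For this $l$, \eqref{eq:izumi} gives
\[
c^n\le A(\nu_l)\,c(F_l^n)\le A(\nu_l)\,c(f^n).
\]
The inequality $c(f^n)\le c^n$ holds by the definition of $c$ as a supremum.
\end{proof}

\section{Germs without Rigidification}

Our examples are lifts of rational maps. The next lemma lets us pass from a rigidification of the lift to the rational map.

\begin{mylem}\label{lem:force}
Let $f$ be dominant, and let $\mg p\subseteq\mg m$ be an ideal. Suppose that $\varphi(\mg p)\subseteq Q\mg p$ for some non-zero $Q\in\mg p$, and that $ab(a+b)$ divides $Q$ for some $a,b\in R$. Let $(\pi,Z,\hat f)$ be a rigidification of an iterate $f^N$. Then for every $k\ge0$, the function $(a/b)\circ f^k\circ\pi$ is a holomorphic map to $\nP^1$ near a very general point $p$ of $Z$.
\end{mylem}

\begin{proof}
Let $H$ be a component at $p$ of $\{Q\circ f^k\circ\pi=0\}$. Since $\varphi^{k+1+m}(\mg p)\subseteq(\varphi^kQ)^{2^m}$, the order of $(\hat f^n)^*\pi^*\mg p$ along $H$ tends to infinity with $n$.

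Suppose that $H\not\subseteq\mc C^\infty(\hat f)$. Then each $\hat f^n$ is a local biholomorphism at some points of $H$ arbitrarily close to $p$. So this order is bounded by the maximal multiplicity of $\pi^*\mg p$ near the compact set $\pi^{-1}(0)$, a contradiction.

Hence $H\subseteq\mc C^\infty(\hat f)$. So in suitable coordinates at $p$, the pull-backs of $a$, $b$ and $a+b$ by $f^k\circ\pi$ are all monomials times units. This forces one of the first two to divide the other \cite[Lemma 4.7]{BM}.
\end{proof}

Let $g$ be a dominant rational self-map of $\nP^{d-1}$, and let $G$ be a homogeneous polynomial lift of $g$. We put
\begin{equation}\label{eq:lift}
f_g=Q\cdot G,\qquad Q=\det dG\cdot\prod_iz_i\prod_{i<j}(z_i+z_j).
\end{equation}
By Euler's identity, the Jacobian of $f_g$ is a non-zero constant times $Q^d\det dG$. So $\mc C(f_g)=\{Q=0\}$ is mapped to $0$, and $f_g$ satisfies the hypothesis of Theorem \ref{thm:main}. Lemma \ref{lem:force} applies to $f_g$, with $\mg p=\mg m$ and $a/b=z_i/z_j$.

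\subsection*{Dimension three}

Rational maps of the plane without holomorphic fixed points were studied by Ivashkovich \cite{I}. We need one that does not acquire a fixed point after blow-ups.

\begin{myces}\label{ces:three}
Let $g=h^{-1}$, where
\[
h[x:y:z]=[x(y+z):y(x+2z):z(x+2y)].
\]
The map $h$ is the standard Cremona involution followed by a linear automorphism. We show that $f_g$ has no rigidification at a point.

We first find the points $q$ such that $(q,q)$ lies on the graph of $h$. The indeterminacy points $[1:0:0]$, $[0:1:0]$, $[0:0:1]$ are blown up to the lines $x=y+z$, $y=x+z$, $z=x+y$ respectively, and none of them lies on its own line. There is no fixed point with $xyz\ne0$, because $y+z=x+2z=x+2y$ forces $x=0$. The three coordinate lines are contracted to $[0:1:1]$, $[1:0:1]$, $[1:1:0]$, and each of these points lies on the line contracted to it. So $q$ is one of these three points. At each of them, $h$ is a holomorphic fixed point germ with vanishing Jacobian.

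Suppose that $(\pi,p,\hat f)$ is a rigidification of $f_g$ at a point. By Lemma \ref{lem:force}, the natural map $\theta:(X,p)\dashrightarrow\nP^2$ is holomorphic. It satisfies $\theta=h\circ\theta\circ\hat f$. So $q=\theta(p)$ is one of the three points above, and $\theta=h^n\circ\theta\circ\hat f^n$ for all $n$.

Let $\omega$ be a non-vanishing holomorphic $2$-form at $q$. Then $(h^n)^*\omega$ vanishes to order at least $n$ at $q$. So $\theta^*\omega$ vanishes to infinite order at $p$. This is absurd, since $\theta$ has generic rank $2$.
\end{myces}

\subsection*{Dimension at least four}

To deal with all iterates, we use a rational map whose action on valuations is piecewise linear, in the spirit of \cite{BDJ}. In our case this action is a fold combined with a drift. Let
\begin{equation}\label{eq:g}
g(s,x,y)=\big(\lambda(s),\ s\,\psi(x)^{21}y^{-7},\ \psi(x)^7y^{14}\big),\qquad\psi(x)=\frac{x}{1+x^2},
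\end{equation}
where $\lambda(s)=s/(1+s)$ or $\lambda(s)=s^2$. We set $k=1$ in the first case and $k=2$ in the second. Write $(s_n,x_n,y_n)=g^n(s,x,y)$.

\begin{myprop}\label{prop:tent}
Let $s,x,y$ be meromorphic functions on a connected complex manifold, with $ds\wedge dx\wedge dy\ne0$. Let $u=\ord_E$ for a prime divisor $E$, and suppose that $u(s)>0$. Then the sequence of signs of $u(x_n)$ is not eventually periodic.
\end{myprop}

\begin{proof}
We have $u(s_n)=k^nu(s)$. Let $X_n,Y_n,W_n\in\nQ$ be the values of $u$ on $x_n,y_n,\psi(x_n)$, divided by $u(s_n)$. If $X_n\ne0$ then $W_n=|X_n|$, and if $X_n=0$ then $W_n\le0$. The vectors $v_n=(X_n,Y_n)$ satisfy
\begin{equation}\label{eq:rec}
k\,v_{n+1}=(1,0)+7B(W_n,Y_n),\qquad B=\begin{pmatrix}3&-1\\1&2\end{pmatrix},\qquad\det B=7 .
\end{equation}

\emph{Step 1: $X_n=W_n=0$ for only finitely many $n$.} Call $(X,Y)\in\nQ^2$ \emph{large} if $|Y|_7>1$ and $3X/Y\equiv e\pmod 7$ for some $e\in\{0,\pm1\}$.

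Suppose that $v_{n+1}$ is large. Then so is $(X',Y')=kv_{n+1}-(1,0)$, and
\[
49\,(W_n,Y_n)=(2X'+Y',\,3Y'-X').
\]
After division by $Y'$, the right side is congruent to $(1+3e)\cdot(1,3)$ modulo $7$, and $1+3e\not\equiv0$. Since $X_n\in\{0,\pm W_n\}$, it follows that $v_n$ is large and $|Y_n|_7=49\,|Y_{n+1}|_7$.

Thus $X_n=0$ and $|Y_n|_7>1$ imply $|Y_0|_7>49^n$. So for large $n$, $X_n=0$ implies that $Y_n$ is $7$-integral. If moreover $W_n=0$, then \eqref{eq:rec} shows by induction that for all $m>n$, $v_m$ is $7$-integral and $kX_m\equiv1\pmod7$. In particular $X_m\ne0$ for $m>n$.

\emph{Step 2: $X_n=0$ for only finitely many $n$.} Let $\Omega=d\log s\wedge d\log x\wedge d\log y$ and $\chi(x)=(1-x^2)/(1+x^2)$. We have
\[
g^*\Omega=343\,\frac{s\lambda'(s)}{\lambda(s)}\,\chi(x)\,\Omega,
\]
and the factor $s\lambda'/\lambda$, evaluated at any $s_n$, has $u$-value $0$. The form $(g^n)^*\Omega$ is a wedge product of logarithmic differentials, so it has at most a simple pole along $E$. Hence the sums $\sum_{m<n}u(\chi(x_m))$ are bounded below.

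The integer $u(\chi(x_m))$ is zero if $X_m\ne0$. It is negative if $X_m=0$ and $W_m<0$. Together with Step 1, this proves the claim.

\emph{Step 3: growth.} Put $\tau=7/k$ and $T_0(X,Y)=B(|X|,Y)$. After a shift of the index, we have $X_n\ne0$ for all $n$, and
\[
v_{n+1}=T(v_n),\qquad T(v)=\tau\,T_0(v)+(1/k,0).
\]
The cone $\mc K=\{2|X|\le Y\}$ is $T_0$-invariant, and on it $T_0$ multiplies $Y$ by at most $5/2$.

The image of $T_0$ lies in $\{2X+Y\ge0\}$. A point of this half-plane outside $\mc K$ has $X>0$, so $T_0$ acts on it as $B$. The eigenvalues $(5\pm i\sqrt3)/2$ of $B$ are not real, so a $B$-orbit stays in $\{X>0\}$ only for a uniformly bounded time. Hence every $T_0$-orbit enters $\mc K$ in bounded time, and $\|T_0^mv\|\le C(5/2)^m\|v\|$.

Since $T_0$ is Lipschitz, $T^m-\tau^mT_0^m$ is bounded for each $m$. Taking $m$ large, we deduce that
\begin{equation}\label{eq:growth}
\limsup_n\|v_n\|^{1/n}\le5\tau/2<\tau\sqrt7 .
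\end{equation}

Also, the linear form $\ell(X,Y)=(2\tau-1)X+\tau Y$ satisfies
\[
\ell(\tau T_0(X,Y))=\tau(7\tau-3)|X|+\tau Y\ge\ell(X,Y).
\]
So $\ell(v_n)$ is strictly increasing.

\emph{Step 4: conclusion.} Suppose that, after a further shift, the signs of $X_n$ have period $N$. Then $v_{(n+1)N}=\tau^NPv_{nN}+b$, where $b\in\nQ^2$ and $P$ is a product of $N$ matrices $B\operatorname{diag}(\pm1,1)$.

In the Euclidean norm $\|Bv\|\ge2\|v\|$. So this affine map has a unique fixed point $v_*$, which is rational. The vector $w=v_0-v_*$ is non-zero, because $\ell(v_N)>\ell(v_0)$.

Since $|\det P|=7^N$, the spectral radius of $P$ is at least $7^{N/2}$. By \eqref{eq:growth}, $w$ and $Pw$ cannot span $\nR^2$. So $w$ is a rational eigenvector, and both eigenvalues of $P$ are integers.

Modulo $7$ we have $B\operatorname{diag}(\pm1,1)\equiv\binom31(\pm1\ \ 2)$. So the trace of $P$ is congruent to a product of factors $2\pm3$, and is prime to $7$. Hence one eigenvalue is prime to $7$. It divides $7^N$, so it is $\pm1$. This contradicts $\|Pv\|\ge2^N\|v\|$.
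\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
(i) For $d=3$ use Counterexample \ref{ces:three}. For $d\ge4$, let $s,x,y$ be three of the standard affine coordinates on $\nP^{d-1}$. Let $g$ act on them by \eqref{eq:g} with $\lambda(s)=s/(1+s)$, and trivially on the others. Suppose that an iterate $f_g^N$ of the germ \eqref{eq:lift} has a rigidification $(\pi,p,\hat f)$ at a point.

By Lemma \ref{lem:force}, $s$ and all the $x_n$ define holomorphic maps $(X,p)\to\nP^1$. The value $s(p)$ is fixed by $s\mapsto s/(1+Ns)$, so $s(p)=0$. Since $x_{n+N}=x_n\circ\hat f$, the sequence $x_n(p)$ is periodic.

Let $u=\ord_p$, which is the order along the exceptional divisor of the blow-up of $p$. Then $u(s)>0$. The sign of $u(x_n)$ is positive if $x_n(p)=0$, negative if $x_n(p)=\infty$, and zero otherwise. So these signs are periodic, against Proposition \ref{prop:tent}.

(ii) Take $\lambda(s)=s^2$ in \eqref{eq:g}. Let $z=(z_0,z_1,z_2)$, $x=z_1/z_0$ and $y=z_2/z_0$. Let $G(s,z)$ be a triple of polynomials, homogeneous of the same degree in $z$, that induces the last two components of $g$. Put $Q=z_0z_1(z_0+z_1)$ and
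\[
f(s,z,w)=\big(s^2,\ Q(z)\,G(s,z),\ w_1^2,\dots,w_{d-4}^2\big).
\]
This germ is dominant, $df_0=0$, and Lemma \ref{lem:force} applies with $\mg p=(z_0,z_1,z_2)$.

Suppose that $(\pi,Z,\hat f)$ is a rigidification of $f^N$. Each $x_n$ is holomorphic to $\nP^1$ at a very general point of $Z$, and $x_{n+N}=x_n\circ\hat f$. Since $\hat f|_Z$ is dominant, the conditions $x_n|_Z\equiv0$ and $x_n|_Z\equiv\infty$ depend only on $n$ modulo $N$.

So the signs of $\ord_Z(x_n)$ are periodic. Moreover $\ord_Z(s)>0$, because $Z\subseteq\pi^{-1}(0)$. This again contradicts Proposition \ref{prop:tent}.
\end{proof}

\subsection*{Some remarks}

\begin{myoss}
In Theorem \ref{thm:main}, the description of $\hat f$ is valid on a Zariski open subset of $Z$. Any periodic orbit of $\hat f|_Z$ inside this subset gives a rigidification at a point for an iterate of $f$. Theorem \ref{thm:counter}(i) shows that such an orbit need not exist.
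\end{myoss}

\begin{myoss}
Two questions are not settled here. In dimension $3$, we do not know whether every dominant germ has an iterate that admits a rigidification, either along a subvariety or at a point. In any dimension $d\ge3$, we do not know whether one can take $N=1$ in Theorem \ref{thm:main}.
\end{myoss}

\end{document}
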